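\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\bar\delta}
\newcommand{\md}{\mathrm d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sk}{\mathsf k}
\newcommand{\uin}{u^{\mathrm{in}}}
\newcommand{\hin}{h^{\mathrm{in}}}

\title{Asymptotic Phase Dynamics for Noisy Oscillatory Media:\\ Convergence to the KPZ Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

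\begin{abstract}
We study reaction-diffusion systems on a ring, driven by space-time white noise, when the reaction is stiff and has a stable limit cycle. The solution is then confined to the cycle and only its phase survives. Assuming that the synchronous oscillation is linearly stable, we prove that the phase, seen in a suitable rotating frame, converges to the Hopf--Cole solution of the Kardar--Parisi--Zhang equation. No symmetry of the reaction and no information on invariant measures is needed. In particular, we justify the reduction of the stochastic complex Ginzburg--Landau equation to the KPZ equation, which is used in the theory of driven-dissipative condensates. The proof removes the stiff term with an invariant of the fast flow, as in the fixed-speed limit for swarming models. The new difficulty is that this invariant leaves divergent terms behind, which have to be averaged up to fourth order.
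\end{abstract}

\section{Introduction}

Many extended systems consist of coupled units that oscillate on their own. Examples are oscillating chemical reactions, neural tissue, arrays of lasers and pumped condensates of exciton-polaritons. The amplitude of each unit relaxes quickly, so one expects the phase alone to matter at large scales \cite{Kur}. Bennett, Grinstein and their coauthors \cite{Ben,Gri} predicted that, in the presence of noise, this phase fluctuates like a growing interface and obeys the Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ}. The same prediction for the complex Ginzburg--Landau equation underlies the theory of coherence in driven-dissipative condensates \cite{Alt,He}, and KPZ scaling has been measured in a one-dimensional polariton condensate \cite{Fon}. These derivations are formal. Our purpose is to prove the prediction in one space dimension, in the weak noise scaling.

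We consider the system
\begin{equation}\label{model}
\partial_t u^\eps=D\,\partial_x^2u^\eps+\frac1{\eps^2}f(u^\eps)+\sigma\xi,\qquad (t,x)\in\R_+\times\T,\qquad u^\eps(0)=\uin,
\end{equation}
where $\T=\R/\mathbb Z$, $u^\eps\in\R^d$ and $f$ is smooth. The eigenvalues of the real matrix $D$ have positive real parts, $\sigma$ is a real matrix, and $\xi$ is a vector of independent space-time white noises. By a solution we mean the maximal continuous mild solution. A change of variables turns \eqref{model} into a fixed system with noise of amplitude $\sqrt\eps$ on a ring of length $1/\eps$.

Let $\gamma$ be a solution of $\gamma'=f(\gamma)$ of minimal period $1$; the value of the period can be absorbed in $\eps$. For $q\in\R$ we call multipliers at $q$ the Floquet multipliers of $y'=(f'(\gamma(t))-q^2D)y$. We first ask that the cycle be stable.
\begin{itemize}
\item[(H1)] At $q=0$ the multiplier $1$ is algebraically simple, and the others have modulus less than $1$.
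\end{itemize}
The basin of attraction $\cB$ of the cycle is then open and carries a smooth asymptotic phase $\Phi:\cB\to\R/\mathbb Z$, see \cite{Guc}. It satisfies $\nabla\Phi\cdot f=1$ and $\Phi(\gamma(\theta))=\theta$. The flow $\varphi_t$ of $f$ obeys
\begin{equation}\label{flow}
\varphi_t(u)=\gamma(\Phi(u)+t)+O(e^{-ct})\quad\text{in }C^2_{\rm loc}(\cB).
\end{equation}
With $\ell(\theta)=\nabla\Phi(\gamma(\theta))$ we set
\begin{equation}\label{coef}
\nu=\int_0^1\ell\cdot D\gamma'\,\md\theta,\qquad
\beta=\int_0^1\ell\cdot D\gamma''\,\md\theta,\qquad
\varsigma^2=\int_0^1|\sigma^T\ell|^2\,\md\theta .
\end{equation}
Our second hypothesis is the linear stability of the synchronous oscillation, as in \cite{GS}.
\begin{itemize}
\item[(H2)] We have $\nu>0$, and for $q\ne0$ all the multipliers have modulus less than $1$.
\end{itemize}
When $D$ is a multiple of the identity, (H2) follows from (H1).

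The limit is found by inserting in \eqref{model} the Ansatz
\begin{equation}\label{ansatz}
u^\eps=\gamma(\theta)+\eps^2u^{(1)}(\theta,t,x)+\dots,\qquad \theta=t/\eps^2+h(t,x).
\end{equation}
The terms of order one give
\[
(\partial_\theta-f'(\gamma))u^{(1)}=-\gamma'\,\partial_th+D\gamma'\,\partial_x^2h+D\gamma''(\partial_xh)^2+\sigma\xi .
\]
Since $\ell'=-f'(\gamma)^T\ell$, the unknown $u^{(1)}$ disappears when we test against $\ell$ and average over a period. What is left is the KPZ equation
\begin{equation}\label{kpz}
\partial_th=\nu\,\partial_x^2h+\beta(\partial_xh)^2+\varsigma\zeta,\qquad h(0)=\hin,
\end{equation}
with $\zeta$ a real space-time white noise. We assume throughout that $\beta\neq0$ and $\varsigma>0$, and we put $\lambda=\beta/\nu$. The Hopf--Cole solution of \eqref{kpz} is $h=\lambda^{-1}\log\cZ$, where $\cZ$ is the It\^o solution of
\begin{equation}\label{she}
\partial_t\cZ=\nu\,\partial_x^2\cZ+\lambda\varsigma\cZ\zeta,\qquad \cZ(0)=e^{\lambda\hin}.
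\end{equation}
The Ansatz \eqref{ansatz} is in fact inconsistent with the noise. The fluctuations around the cycle have size $\sqrt\eps$ rather than $\eps^2$, and the neglected terms have size $1/\eps$. Our main result says that they only shift the frequency.

\begin{thm}\label{main}
Assume {\rm(H1)}, {\rm(H2)}, $\beta\ne0$ and $\varsigma>0$. There are constants $\omega_\eps=\eps^{-2}+O(\eps^{-1})$, depending only on $f,D,\sigma$, with the following property. Let $\uin:\T\to\cB$ be H\"older continuous of every exponent less than $1/2$, and suppose that $\Phi(\uin)$ has a continuous lift $\hin:\T\to\R$. Let $T>0$.

With probability tending to $1$ as $\eps\to0$, the solution of \eqref{model} exists on $[0,T]$ and stays in $\cB$. On this event let $\phi^\eps$ be the continuous lift of $\Phi(u^\eps)$ starting from $\hin$, and put $\phi^\eps=0$ otherwise. Then $\phi^\eps-\omega_\eps t$ converges in law in $C([0,T]\times\T)$ to the Hopf--Cole solution of \eqref{kpz}. Moreover, for any $t_0>0$, $u^\eps-\gamma(\phi^\eps)\to0$ in probability, uniformly on $[t_0,T]\times\T$.
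\end{thm}

The initial datum may be far from the cycle. It enters the limit only through its projection along the fast flow. For the Ginzburg--Landau equation this projection and the coefficients are explicit.

\begin{thm}\label{cgl}
Let $b\neq c$ be real numbers with $1+bc>0$, and let $\psi^\eps$ solve
\begin{equation}\label{cgleq}
\partial_t\psi^\eps=(1+ib)\,\partial_x^2\psi^\eps+\frac{1+ic}{\eps^2}\,(1-|\psi^\eps|^2)\psi^\eps+\xi_1+i\xi_2
\end{equation}
on $\T$. Suppose that the initial datum $\psi^{\rm in}$ is H\"older continuous of every exponent less than $1/2$, has no zero, and has winding number $0$. Then with probability tending to $1$ the solution has no zero on $[0,T]\times\T$. For suitable constants $C_\eps=O(1/\eps)$, the field $\arg\psi^\eps-c\log|\psi^\eps|-C_\eps t$ converges in law in $C([0,T]\times\T)$ to the Hopf--Cole solution of
\[
\partial_th=(1+bc)\,\partial_x^2h+(c-b)(\partial_xh)^2+\sqrt{1+c^2}\,\zeta,\qquad h(0)=\arg\psi^{\rm in}-c\log|\psi^{\rm in}| .
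\]
Moreover $|\psi^\eps|\to1$ in probability, uniformly on $[t_0,T]\times\T$ for any $t_0>0$.
\end{thm}

The condition $1+bc>0$ is the whole Benjamin--Feir stable range. Both theorems concern the weak noise limit on a ring. They say nothing about large times at a fixed noise level, where phase slips have to be taken into account.

Let us compare with earlier work. Without noise, phase equations have been justified in \cite{MS,DSSS}, and the stability of synchronous oscillations is proved in \cite{GS}. With noise, the results we know reduce to finitely many phases. This is the case for stochastic differential equations \cite{Kat,GPS} and, recently, for the position of a front \cite{EFHP}. On the other hand, the KPZ equation has been derived from particle systems through an exact or approximate Hopf--Cole transform \cite{BG,DT,Yang}, from systems with known invariant measures through energy solutions \cite{GJ,GP2}, and from scalar growth equations through regularity structures \cite{HQ,HX}. The intermediate disorder result of \cite{HQ} is the closest to ours in its scaling. In those models the height is a microscopic variable, or the primitive of a conserved one. System \eqref{model} has in general no conservation law and no explicit invariant measure, and its linearization depends on the unknown phase. We are not aware of an earlier proof of a KPZ limit for such a system, even for \eqref{cgleq}.

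Our starting point is the work of Bostan and Carrillo \cite{BC} on kinetic equations with the stiff drift $\eps^{-1}(\alpha-\beta|v|^2)v$, which is also the reaction term of \eqref{cgleq} when $c=0$. They trap the dynamics near the attracting sphere, eliminate the stiff term by testing against invariants of its flow, and solve the adjoint problem by integrating along that flow. We follow these three steps. The invariant is here $\Phi(u)-t/\eps^2$, and the test function is its exponential. It is not invariant under diffusion and noise, which act as fast as the reaction at distances of order $\eps$. We therefore correct it by summing along the full linearized flow. This is a form of the perturbed test function method \cite{PSV}. The idea of identifying the limit through an approximate Hopf--Cole transform comes from \cite{BG,DT}. The linearized flow has no spectral gap, and the corrections converge for two reasons: the choice $\lambda=\beta/\nu$ at second order, and reflection symmetry at third order.

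Section \ref{sec:exp} expands the solution over one period. In Section \ref{sec:hc} we construct the corrected Hopf--Cole transform and prove that the solution is trapped near the cycle. The terms of third and fourth order are averaged in Section \ref{sec:av}. Theorem \ref{main} is proved in Section \ref{sec:lim} and Theorem \ref{cgl} in Section \ref{sec:gl}. The initial layer is treated in Appendix \ref{app}.

\section{Local expansions}\label{sec:exp}

\subsection{Preliminaries on phase coordinates and notations}

We use the variables $t/\eps^2$ and $x/\eps$, still called $t$ and $x$. With $\delta=\sqrt\eps$, $N=\delta^{-2}$ and $t_*=T\delta^{-4}$, the equation becomes
\begin{equation}\label{micro}
\md u=(D\partial_x^2u+f(u))\,\md t+\delta\sigma\,\md W,\qquad x\in\R/N\mathbb Z,\quad 0\le t\le t_*,
\end{equation}
where $W$ is a cylindrical Wiener process for a filtration $(\cF_t)$. Fields are seen as periodic functions on $\R$, and $\|\cdot\|$ is the supremum norm. We always take $\delta$ small. A number $\kappa\in(0,1/100)$ will be fixed in Section \ref{sec:av}, and $\bd=\delta^{1-\kappa}$.

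Let $P^t=e^{t\nu\partial_x^2}$ and $P=P^1$. Its kernel $p_t$ on the ring satisfies
\begin{equation}\label{heat}
\|\partial_x^jp_t\|_{L^1}\le Ct^{-j/2},\qquad \|\partial_x^jp_t\|_{L^2}^2\le Ct^{-j-1/2},\qquad 0<t\le t_*+2 .
\end{equation}
The noise acting during $[t,t+1]$ is described by
\[
g_t(s,\cdot)=\int_t^{t+s}e^{(t+s-s')D\partial_x^2}\sigma\,\md W_{s'},\qquad 0\le s\le1 .
\]
This centered Gaussian field is independent of $\cF_t$, and its law is invariant under translations and reflections in $x$. By Kolmogorov's criterion its supremum over a unit box in $(t,s,x)$ has moments bounded uniformly in $N$. A union bound shows that $\sup_{t\le t_*+1}\|g_t\|$ is $O(\delta^{-\kappa/4})$ in every $L^m(\Omega)$. In particular
\begin{equation}\label{omega}
\Omega_0=\Big\{\sup_{t\le t_*+1}\|g_t\|\le\delta^{-\kappa/2}\Big\}\quad\text{satisfies}\quad \mathbb P(\Omega_0^c)=O(\delta^m)\ \text{ for all }m .
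\end{equation}

The normal bundle of a closed curve in $\R^d$ is trivial. Near the cycle we can therefore use coordinates $\chi=(\phi,\rho)\in\R\times\R^{d-1}$, where $\phi$ is a lift of $\Phi(u)$ and the cycle is $\{\rho=0\}$. We write $u=\Psi(\chi)$ and $e=(1,0,\dots,0)$, so that $\Psi(\theta e)=\gamma(\theta)$. To a field $\chi$ we associate its smoothed phase and its small variables
\begin{equation}\label{vars}
\Theta=P\phi,\qquad v=\cD\chi=(a,k),\qquad a=\chi-\Theta e,\qquad k=\partial_x\Theta .
\end{equation}
The operator $\cD$ annihilates constant multiples of $e$. It maps the linear phase $xe$ to the constant $v_*=(0,1)$.

By a kernel we mean a finite measure with finite moments of all orders. A kernel on $\R$ of mass zero is the derivative of a kernel, whose absolute moment of order $p$ is bounded by the absolute moment of order $p+1$ of the original one. Thus $1-P=\partial_x^2\,\pi*$, where $\pi$ and $\pi'$ are kernels. With $a_1=\phi-\Theta$ we have
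\begin{equation}\label{ident}
(1-P)\Theta=\pi'*k,\qquad \partial_xk=p_1''*a_1+p_1'*k,\qquad a_1=\partial_x(\pi'*a_1+\pi*k).
\end{equation}

A \emph{local monomial} is an expression $F(\theta;v,g)(x)$ of the form
\[
\delta^{2l}\int\sk_\theta(\md y,\md s)\big[v(x+y_1),\dots,v(x+y_i),\delta g(s_1,x+y_{i+1}),\dots,\delta g(s_j,x+y_{i+j})\big],
\]
where $\sk_\theta$ is a tensor valued measure on $\R^{i+j}\times[0,1]^j$, $1$-periodic in $\theta$, and
\[
|F|_p=\sum_{n\le p}\sup_\theta\int(1+|y|)^p\,|\partial_\theta^n\sk_\theta|<\infty\quad\text{for all }p .
\]
Its \emph{weight} is $i+j+2l$. A \emph{local polynomial} is a finite sum of monomials of weight at most $4$. We use the following conventions.
\begin{itemize}
\item Kernels may depend on $\delta$. Their norms are bounded uniformly in $\delta$ unless they appear in an estimate. There $|F|$ means $|F|_p$ for a fixed large $p$, which is increased finitely many times along the proof.
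\item Polynomials are only evaluated at fields $v=\cD\chi$. When $\theta$ is not displayed, it equals $\Theta(x)$.
\item $F_x$ is the derivative in $x$ at fixed $\theta$, and $F^\sharp=(\lambda+\partial_\theta)F$.
\item $F$ is \emph{noise free} if it does not involve $g$, and \emph{centered} if its expectation in $g$ vanishes. A noise free polynomial is linear, quadratic or cubic if $l=0$ and $i=1,2,3$.
\item $F$ is \emph{even}, or \emph{odd}, if it commutes, or anticommutes, with the reflection $x\to-x$. This reflection changes the sign of $k$.
\end{itemize}
Taking the expectation in $g$ gives a noise free polynomial with the same weights and parity, because the moments of $g$ are bounded, translation and reflection invariant, and zero at odd orders.

\subsection{Estimates on the linearized flow}

Let $U_\theta(t,s)$ be the propagator of $\partial_ty=D\partial_x^2y+f'(\gamma(\theta+t))y$, for a constant $\theta$. It is a convolution. By the Duhamel series, its kernel and the $\theta$-derivatives of this kernel are bounded by $C(t-s)^{-1/2}e^{-cx^2/(t-s)}$ for $0<t-s\le1$. The matrix $\Psi'_\theta=\Psi'(\theta e)$ has first column $\gamma'(\theta)$, and its inverse has first row $\ell(\theta)$. We put
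\[
S_\theta=(\Psi'_\theta)^{-1}U_\theta(1,0)\Psi'_\theta,\qquad
\Gamma_\theta g_t=(\Psi'_\theta)^{-1}\int_0^1U_\theta(1,s)\sigma\,\md W_{t+s}.
\]
The last integral equals $g_t(1)+\int_0^1U_\theta(1,s)f'(\gamma(\theta+s))g_t(s)\,\md s$, so $\delta\Gamma_\theta g$ is a local monomial. Denoting symbols by hats, we define the action on the small variables by
\[
\hat B_\theta(q)(a,k)=\hat\cD(q)\hat S_\theta(q)\Big(a+\frac{k}{iq}\,e\Big),\qquad\text{so that}\quad B_\theta\cD=\cD S_\theta .
\]
A family of smooth kernels $\sk_{n,\theta}$, $n\ge1$, has \emph{order} $j$ if for all $i,l,p$
\[
|\partial_\theta^i\partial_y^l\sk_{n,\theta}(y)|\le Cn^{-(1+j+l)/2}\,(1+|y|/\sqrt n)^{-p}.
\]

\begin{lemma}\label{lin}
1. The symbol $\hat S_\theta$ is an even Schwartz function of $q$, smooth in $\theta$, and
\begin{equation}\label{symbol}
\hat S_\theta(q)=\begin{pmatrix}1-\nu q^2+O(q^4)&O(q^2)\\ O(q^2)&M_\theta+O(q^2)\end{pmatrix},
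\end{equation}
where $M_\theta$ has spectral radius less than $1$.

2. $S_\theta^n$ has order $0$. The $k$ and $a$ components of $\cD S_\theta^n$ have orders $1$ and $2$. Those of $B_\theta^n$ have orders $0$ and $1$.

3. We have $\hat B_\theta^n=\mu^n\,w_\theta\tilde w_\theta^T+\hat E_{n,\theta}$. The Schwartz seminorms of $\hat E_{n,\theta}$ and of its $\theta$-derivatives decay exponentially in $n$. The smooth vector $\tilde w_\theta(q)$ is supported in an interval where $\mu$ and $w_\theta$ are smooth and
\[
0<\mu(q)=1-\nu q^2+O(q^4)\le e^{-\nu q^2/2},\qquad w_\theta(-q)=\overline{w_\theta(q)},\qquad w_\theta(0)=v_* .
\]

4. For $0\le n\le\delta^{-1}$ and every $i$, $\E|\partial_\theta^i\cD S_\theta^n\Gamma_\theta g(x)|^2\le C(1+n)^{-3/2}$.
\end{lemma}

\begin{proof}
The symbol depends smoothly on $q^2$. An energy estimate in a scalar product for which $D$ is coercive gives $|\hat S_\theta(q)^n|\le Ce^{-cnq^2}$ for large $q$, and similar bounds for the derivatives. At $q=0$, $\gamma'$ solves the linearized equation and $\ell$ its adjoint. This gives the block structure. By Duhamel's formula the derivative in $q^2$ of the first entry is $-\int_0^1\ell\cdot D\gamma'\,\md\theta=-\nu$.

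The eigenvalues of $\hat S_\theta(q)$ are the multipliers at $q$, which do not depend on $\theta$. For small $q$ one of them, $\mu(q)$, is simple and close to $1$. By \eqref{symbol} it has the stated expansion, and its projector is $\Pi_\theta(q)=ee^T+O(q^2)$. Let $\vartheta$ be an even cutoff with small support, equal to $1$ near $0$. By (H1) and (H2), $\hat S_\theta^n-\vartheta\mu^n\Pi_\theta$ decays exponentially in the Schwartz space. It annihilates $e$ at $q=0$, so its first column can be divided by $q$. The functions $(\vartheta\mu^n)(q/\sqrt n)$ are bounded in the Schwartz space, and each factor $q$ raises the order by one. The $a$ component of $\hat\cD\Pi_\theta$ is $O(q^2)$ and its $k$ component is $iqe^T+O(q^3)$. This proves 2, and also 3 with $w_\theta=\hat\cD\Pi_\theta e/(iq)$.

For $n\ge1$, assertion 4 follows from It\^o's isometry, because a kernel of order $1$ has squared $L^2$ norm $O(n^{-3/2})$. For $n=0$ it follows from the Gaussian bound on $U_\theta$.
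\end{proof}

The phase will have Brownian regularity up to the distance $\delta^{-1/2}$. We measure this by the seminorms
\[
\|\chi\|_x=\sup_{y\in\R}\frac{|\chi(x+y)-\phi(x)e|}{1+|y|^{1/2}+\delta^{1/4}|y|}.
\]

\begin{lemma}\label{decay}
Let $1\le n\le\delta^{-1}$. Then $|\cD S^n_\theta\chi(x)|\le Cn^{-1/4}\|\chi\|_x$. If $R_3$ is an even cubic polynomial, seen as a symmetric trilinear map, then for $i=0,1$
\begin{equation}\label{cubicdecay}
\big|\partial_\theta^i\{R_3(\theta;\cD S_\theta^n\chi_1,\cD S_\theta^n\chi_2,\cD S_\theta^n\chi_3)\}(x)\big|\le Cn^{-5/4}\,\|\chi_1\|_x\|\chi_2\|_x\|\chi_3\|_x .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $\phi(x)=0$ and $\|\chi\|_x=1$. The denominator in $\|\chi\|_x$ is at most $Cn^{1/4}(1+|y|/\sqrt n)$. By Lemma \ref{lin}, the field $(a,k)=\cD S_\theta^n\chi$ and its $\theta$-derivative satisfy
\[
|k(x+y)|\le Cn^{-1/4}(1+|y|),\qquad |a(x+y)|+|\partial_xk(x+y)|\le Cn^{-3/4}(1+|y|).
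\]
Hence $(a,k)(x+y)=k(x)v_*+O(n^{-3/4}(1+|y|)^2)$. Since $R_3$ is even and $v_*$ changes sign under reflection, $R_3(\theta;v_*,v_*,v_*)=0$. Every other term contains a factor $n^{-3/4}$.
\end{proof}

\subsection{Expansion over one period}

\begin{pro}\label{period}
There are $r_0>0$ and even local polynomials $X_h$, $0\le h\le1$, of weights between $1$ and $4$ and with norms bounded uniformly in $h$, such that the following holds. If $\|v_t\|+\delta\|g_t\|\le r\le r_0$, the solution exists up to time $t+1$ and
\begin{equation}\label{onestep}
\chi_{t+h}=(\Theta_t+h)e+X_h(\Theta_t;v_t,g_t)+O(r^5).
\end{equation}
The part of weight one of $X_1$ is $S_\theta\chi_t-\Theta_te+\delta\Gamma_\theta g_t$. Without noise, the statement also holds for non periodic fields on $\R$.
\end{pro}

\begin{proof}
Take $t=0$. Call a field expandable if it is a local polynomial in $(\Theta;v,g)$ up to $O(r^5)$. Sums and products of expandable fields are expandable. So are smooth functions, periodic in $\Theta$, of $\Theta$ and of expandable fields of size $O(r)$. We may also substitute expandable fields into a local monomial. Indeed, Taylor's formula and
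\begin{equation}\label{shift}
\Theta(x+y)=\Theta(x)+\int_0^yk(x+z)\,\md z
\end{equation}
bring all the coefficients back to the point $x$, at the cost of finitely many moments and $\theta$-derivatives. These operations commute with reflection.

Put $\eta(h)=u(h)-\gamma(\Theta+h)$. Then $\eta(0)=\Psi(\Theta e+a)-\Psi(\Theta e)$ and, with $\gamma$ evaluated at $\Theta+s$,
\begin{equation}\label{eta}
\eta(h)=e^{hD\partial_x^2}\eta(0)+\delta g(h)+\int_0^he^{(h-s)D\partial_x^2}\big\{D\gamma'\partial_xk+D\gamma''k^2+f(\gamma+\eta)-f(\gamma)\big\}\md s .
\end{equation}
By \eqref{ident} and Gronwall's lemma, $\|\eta\|\le Cr$. Write \eqref{eta} as $\eta=\eta_1+\mathcal A\eta+\mathcal N(\eta)$, where $\mathcal A$ contains the term $f'(\gamma)\eta$, $\mathcal N$ is at least quadratic, and $\eta_1$ is expandable. The operator $\mathcal A^n$ is an integral, over a time simplex of volume at most $1/n!$, of a product of $n$ kernels with Gaussian bounds and $n$ factors $f'(\gamma(\Theta(x+y_j)+s_j))$. Expanding these factors by \eqref{shift}, we see that $\mathcal A^n$ maps a given expandable field to one whose norms and remainder constant are at most $C_p^n/n!$. Thus $(1-\mathcal A)^{-1}$ preserves expandable fields. Each iteration of $\eta\mapsto(1-\mathcal A)^{-1}(\eta_1+\mathcal N(\eta))$ gains a power of $r$, so $\eta$ is expandable. Applying $\Psi^{-1}$ gives \eqref{onestep}.

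At weight one the coefficients are frozen at $\theta$. Since $\gamma''=f'(\gamma)\gamma'$, the field $\eta+\gamma'(\theta+h)\Theta$ then solves the linearized equation with noise $\delta\sigma\,\md W$ and initial value $\Psi'_\theta\chi$. This identifies the part of weight one.
\end{proof}

Let $\tilde\phi=\phi_{t+h}-\Theta_t-h$. From \eqref{vars} and \eqref{ident} we get
\[
\Theta_{t+h}-\Theta_t-h=P\tilde\phi-\pi'*k_t,\qquad k_{t+h}=p_1'*\tilde\phi+Pk_t .
\]
Consequently $\Theta_{t+h}-\Theta_t-h$ and $v_{t+h}$ are also expandable and of size $O(r)$. The part of weight one of $v_{t+1}$ is $B_\theta v_t+\delta\cD\Gamma_\theta g_t$.

\section{The corrected Hopf--Cole transform}\label{sec:hc}

Until the proof of Theorem \ref{main} we assume that the initial datum of \eqref{micro} is $\cF_0$-measurable and well prepared:
\begin{equation}\label{prepared}
\|\rho_0\|+\|\phi_0-\hin(\eps\,\cdot)\|\le\delta^{1-\kappa/2}.
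\end{equation}
Then $\|v_0\|\le C\delta^{1-\kappa/2}$, and $|\Theta_0(x+y)-\Theta_0(x)|\le C\delta^{1-\kappa/2}|y|^{1/2}$ for $|y|\ge1$. We introduce
\[
V_t=\exp\big(\lambda(\Theta_t-t)-(\varpi_2\delta^2+\varpi_4)t\big),\qquad |\varpi_2|\le C,\quad|\varpi_4|\le\delta^{7/2}.
\]
The constant $\varpi_2$ is chosen in Proposition \ref{master} and $\varpi_4$ in Proposition \ref{average}. Given large constants $K$ and $A$, let $\tau\le t_*$ be the largest time up to which
\begin{gather}
\|\log V_t\|\le K,\qquad \|v_t\|\le\bd,\label{stop1}\\
\|\Theta_t(\cdot+y)-\Theta_t\|\le A\bd\,|y|^{1/2}\quad\text{for }1\le|y|\le\delta^{-1/2}.\label{stop2}
\end{gather}
It is a stopping time. By chaining, these bounds give $\sup_x\|\chi_t\|_x\le CA\bd$. From now on constants may depend on $K$, $T$ and $\hin$. Pathwise estimates are understood on $\Omega_0$ and for $t\le\tau$, where Proposition \ref{period} applies with $r=2\bd$.

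Let $F$ be noise free, with weights at least $w\ge1$. Expanding $(VF)_{t+h}/V_t$ and separating the expectation in $g_t$, we obtain
\begin{equation}\label{Th}
(VF)_{t+h}=V_t\,(\cT_hF+\cM_hF)+O(|F|\delta^{13/3}),\qquad 0\le h\le1 .
\end{equation}
Here $\cT_hF$ is noise free and $\cM_hF$ is centered, and both are evaluated at time $t$. They have weights at least $w$, the parity of $F$, and norms at most $C|F|$. They do not involve $\varpi_4$, whose contribution $O(\delta^{7/2}\bd)$ is in the remainder. If $F$ has the single weight $w$, the part of weight $w$ of $\cT_1F$ is
\begin{equation}\label{mehler}
\cL F(\theta;v)=\E\,F(\theta;B_\theta v+\delta\cD\Gamma_\theta g).
\end{equation}
If $F=\delta^wc(\theta)$, the part of weight $w$ of $\cT_hF$ is $\delta^wc(\theta+h)$. We shall also use the product rule
\begin{equation}\label{product}
VF_x=\partial_x(VF)-VkF^\sharp .
\end{equation}
Centered terms are controlled by the following estimate.

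\begin{lemma}\label{mart}
Let $F$ be centered, with weights at least $w$, and let $\psi_s$ be deterministic functions on the ring. For $m\ge2$ and integers $n'\le n$,
\[
\Big\|\int_{n'}^n\mathbf 1_{s<\tau}\langle\psi_s,V_sF_s\rangle\,\md s\Big\|_{L^m(\Omega)}\le C|F|\,\delta\bd^{\,w-1}\Big(\int_{n'}^n\|\psi_s\|_{L^2}^2\,\md s\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Given $\cF_s$, the variable $I_s=\mathbf 1_{s<\tau}\langle\psi_s,V_sF_s\rangle$ is a centered polynomial of degree at most $4$ in the noise. A Cameron--Martin shift of norm one changes $g_s(s',\cdot)$ by a function bounded in $L^2$, uniformly in $s'$. The kernels satisfy $|\sk_\theta|\le|\sk_0|+\int_0^1|\partial_\theta\sk_{\theta'}|\,\md\theta'$. By the Cauchy--Schwarz inequality in $x$, the Malliavin derivative of $I_s$ therefore has norm at most
\[
C|F|\,\delta\bd^{\,w-1}(1+\delta\|g_s\|/\bd)^3\,\|\psi_s\|_{L^2}.
\]
The Gaussian Poincar\'e inequality and the equivalence of moments for Gaussian polynomials give $\|I_s\|_{L^m}\le C|F|\delta\bd^{\,w-1}\|\psi_s\|_{L^2}$. For each $h\in[0,1)$, the $I_{j+h}$, $j\in\mathbb N$, are martingale differences. We apply Burkholder's inequality and integrate in $h$.
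\end{proof}

The next lemma solves the adjoint problem at second order. There is a single obstruction.

\begin{lemma}\label{adjoint}
Let $Q$ be an even quadratic polynomial with $Q(\theta;v_*)=0$ for all $\theta$. There are quadratic polynomials $G$, even, and $J'$, odd, such that at fixed $\theta$
\begin{equation}\label{adj}
Q+G\circ B_\theta-PG=J'_x .
\end{equation}
\end{lemma}

\begin{proof}
To a quadratic polynomial $F=\int v(x+y_1)^T\sk(\md y)\,v(x+y_2)$ with symmetric kernel we associate the Hermitian matrix $\hat F(q)=\int e^{iq(y_2-y_1)}\sk(\md y)$. It satisfies $\hat F(-q)=\overline{\hat F(q)}$. If $\hat F=0$, then $\int v(x)^T\sk(\md y)v(x+y_2-y_1)=0$, and therefore
\[
F=\partial_x\int\!\!\int_0^{y_1}v(x+z)^T\sk(\md y)\,v(x+z+y_2-y_1)\,\md z .
\]
The matrices of $G\circ B_\theta$ and $PG$ are $\hat B_\theta^*\hat G\hat B_\theta$ and $\hat G$. So it is enough to solve $\hat G=\hat Q+\hat B_\theta^*\hat G\hat B_\theta$. For $q\neq0$ the solution is
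\[
\hat G=\hat Q+\sum_{n\ge1}(\hat B_\theta^n)^*\,\hat Q\,\hat B_\theta^n .
\]
We use the third part of Lemma \ref{lin}. The terms containing $\hat E_{n,\theta}$ are summable in the Schwartz space. The others add up to
\[
\frac{\mu^2\,w_\theta^*\hat Qw_\theta}{1-\mu^2}\;\overline{\tilde w_\theta}\,\tilde w_\theta^T .
\]
The function $w_\theta^*\hat Qw_\theta$ is real and even in $q$, and its value at $0$ is $Q(\theta;v_*)=0$. The quotient is thus smooth. Hence $\hat G-\hat Q$ is a Schwartz function, smooth in $\theta$, and $\hat G$ is the matrix of a local polynomial. Finally we take the even part of \eqref{adj}.
\end{proof}

\begin{pro}\label{master}
There are an even quadratic polynomial $G$ and a bounded constant $\varpi_2$ such that $Z=V(e^{\lambda a_1}+G)$ satisfies
\begin{equation}\label{mastereq}
\begin{split}
Z_{t+1}-PZ_t={}&\lambda\delta\,V\,e\cdot\Gamma_\Theta g+VF_{\rm c}+V\big(\delta^2c(\Theta)+R-\varpi_4\big)\\
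&+\partial_x(VJ)+\partial_x^2(VL)+O(\delta^{13/3}),
\end{split}
\end{equation}
the right hand side being evaluated at time $t$. Here $F_{\rm c}$ is centered with weights at least $2$, $\int_0^1c\,\md\theta=0$, $R$ is even and noise free with weights $3$ and $4$, $J$ is odd and quadratic, and $L$ is even and linear. None of them depends on $\varpi_4$.
\end{pro}

\begin{proof}
The field $Z^0=Ve^{\lambda a_1}$ is a deterministic multiple of $e^{\lambda\phi}$. By Proposition \ref{period}, and by \eqref{shift} under the Gaussian kernel of $P$,
\[
Z^0_{t+1}-PZ_t^0=V(F^0-\varpi_4)+O(\delta^{13/3}),
\]
with $F^0$ even and of weights at least one. Its part of weight one is
\[
\lambda(e\cdot S_\theta\chi-P\phi)+\lambda\delta\,e\cdot\Gamma_\theta g .
\]
By \eqref{symbol}, the symbol of the first term is $O(q^4)$ on $\phi=a_1+\Theta$ and $O(q^2)$ on $\rho$. This term is therefore $L_{xx}$ for an even linear $L$ with Schwartz kernel. Here we use that $\Phi$ is the asymptotic phase: for another choice of phase a term in $\rho$ would remain. Applying \eqref{product} twice gives
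\[
VL_{xx}=\partial_x^2(VL)-\partial_x(VkL^\sharp)-Vk(L_x)^\sharp .
\]

Let $Q^0$ be the part of $F^0$ which is quadratic in $v$ and of weight two. To compute $Q^0(\theta;v_*)$ we solve the equation without noise on $\R$, starting from $\gamma(\theta+kx)$ with $k$ a small constant. In \eqref{eta} we have $\eta(0)=0$ and the source is $D\gamma''k^2$. Freezing the coefficients at $x=0$ and testing with $\ell$, we find $\phi(1,0)=\theta+1+\beta k^2+O(k^3)$. As $Pe^{\lambda kx}=e^{\nu\lambda^2k^2}e^{\lambda kx}$, this yields
\[
Q^0(\theta;v_*)=\lambda\beta-\nu\lambda^2=0 .
\]
The polynomial $Q=Q^0-k(L_x)^\sharp$ also vanishes at $v_*$. Let $G$ and $J'$ be given by Lemma \ref{adjoint}. By \eqref{Th} and \eqref{mehler}, the expansion of $\{(VG)_{t+1}-P(VG)_t\}/V_t$ consists of $G\circ B_\theta-PG$, a function of $\theta$ times $\delta^2$, centered terms, and terms of weight at least $3$. The quadratic terms thus add up to $VJ'_x$, to which we apply \eqref{product}, and $J=J'-kL^\sharp$.

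After taking expectations in $g$, the only other term of weight two is $\delta^2(c_0(\theta)-\varpi_2)$, with $c_0$ independent of $\varpi_2$. We choose $\varpi_2=\int_0^1c_0\,\md\theta$.
\end{proof}

We integrate \eqref{mastereq} over real times, so that $c(\Theta)$ is averaged by the rotation. Put
\[
\bar Z_n=\int_0^1P^{2-h}Z_{n+h}\,\md h=V_n\,(1+O(\bd)).
\]
For integers $n'\le n\le\tau$ we have the Duhamel formula
\begin{equation}\label{duhamel}
\bar Z_n=P^{n-n'}\bar Z_{n'}+\int_{n'}^nP^{1+n-s}(Z_{s+1}-PZ_s)\,\md s .
\end{equation}
It shows that the solution cannot leave the neighbourhood of the cycle while $\log V$ is bounded.

\begin{pro}\label{trap}
For each $K$ one can choose $A$ so that, with probability tending to $1$, the bound \eqref{stop2} and the bound on $v$ in \eqref{stop1} hold on $[0,\tau]$ with their right hand sides divided by two.
\end{pro}

\begin{proof}
1. The constants in this step do not depend on $A$. Let $n\le\tau$, $0\le x\le N$ and $1\le y\le\delta^{-1/2}$ be integers. We take the difference of \eqref{duhamel} between $x+y$ and $x$, with $n'=\max(0,n-\lceil\delta^{-3}\rceil)$, and use \eqref{heat}.

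The first term contributes $C\bd\sqrt y$ if $n'=0$, by \eqref{prepared}, and $Cy\delta^{3/2}$ otherwise.

For the centered terms we use Lemma \ref{mart} with $w=1$. Since $\int_0^\infty\min(s^{-1/2},y^2s^{-3/2})\,\md s\le Cy$, their contribution is $O(\delta\sqrt y)$ in every $L^m(\Omega)$. With probability tending to $1$ it is at most $\bd\sqrt y$ for all $(n,x,y)$ at once.

On $[j,j+1]$ we have $\Theta_s=\Theta_j+s-j+O(\bd)$ and $V_s=V_j+O(\bd)$, and both fields have Lipschitz constants $O(\bd)$. As $c$ has mean zero,
\[
\int_j^{j+1}P^{1+n-s}\big(V_s\,\delta^2c(\Theta_s)\big)\md s=P^{n-j}O(\bd^3).
\]
These terms, together with $R$, $\varpi_4$ and the remainder, contribute $Cy\,\delta^{-3/2}\bd^3$.

The term in $J$ contributes $Cy\bd^2|\log\delta|$. The term in $L$ contributes
\[
C\bd\int_1^\infty\min(s^{-1},ys^{-3/2})\,\md s\le C\bd\,(1+\log y).
\]
Since $y\le\delta^{-1/4}\sqrt y$, the sum is at most $C\bd\sqrt y$. We take logarithms, and pass to real $t,x,y$ at a cost $O(\bd)$. This gives \eqref{stop2} with a constant $C_K$ in place of $A$, and we set $A=2C_K$.

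2. Fix an integer $n$. For $n\le t\le\tau$ we apply Proposition \ref{period} $n$ times, and freeze the coefficients at $\theta=\Theta_{t-n}(x)$ by \eqref{shift}. We obtain
\[
|v_t(x)|\le|B_\theta^nv_{t-n}(x)|+C_n(\delta^{1-\kappa/2}+\bd^2).
\]
By Lemma \ref{decay} the first term is at most $CAn^{-1/4}\bd$, which is less than $\bd/4$ if $n$ is large. The second is $o(\bd)$. For $t\le n$, Proposition \ref{period} and \eqref{prepared} give $\|v_t\|\le C_n\delta^{1-\kappa/2}=o(\bd)$.
\end{proof}

We keep this value of $A$ from now on.

\section{The non linear terms}\label{sec:av}

The time interval has length $T\delta^{-4}$, so the terms of weight up to four in \eqref{mastereq} cannot be discarded by size. We show that their effect is that of a constant. Fix $m\ge2$, and for a random field $Y$ set
\[
[Y]=\sup_{n,x}\Big\|\mathbf 1_{\Omega_0\cap\{n\le\tau\}}\int_0^n(P^{1+n-s}Y_s)(x)\,\md s\Big\|_{L^m(\Omega)}.
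\]

\begin{lemma}\label{rules}
1. If $\|Y_s\|\le b$ for $s\le\tau$ on $\Omega_0$, then $[\partial_x^jY]\le C\delta^{2j-4}|\log\delta|\,b$ for $j=0,1,2$. If the bound holds for $s\le\tau+1$, then $[\partial_x^j(Y_{\cdot+h}-Y)]\le C|\log\delta|\,b$ for $j=0,1$ and $0\le h\le1$.

2. Suppose that $Y_s$ is $\cF_{s+1}$-measurable, $\E(Y_s|\cF_s)=0$ and $\E\|Y_s\|^m\le b^m$. Then $[\partial_x^jY]\le C\delta^{2j-2}|\log\delta|\,b$ for $j=0,1$.

3. If $F$ is noise free with weights at least $2$, then $[V(F-\cT_hF)]\le C|F|\delta^{1/4}$. If $F$ has the single weight $2$, then $[\partial_x(V(F-\cL F))]\le C|F|\delta^{1/4}$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{heat}. For the second we shift the variable $s$. This leaves two boundary terms of size $b$ and the integral of $(P^h-1)P^{1+n-s}Y_s$, whose integrand is at most $Cb/(1+n-s)$. Assertion 2 follows from \eqref{heat} and Burkholder's inequality, as in Lemma \ref{mart}.

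For 3 we write, using \eqref{Th},
\[
V(F-\cT_hF)=VF-(VF)_{\cdot+h}+V\cM_hF+O(|F|\delta^{13/3}).
\]
Lemma \ref{mart} with $w=2$ gives $[V\cM_hF]\le C|F|\bd$, and the other terms are covered by 1. After taking $\partial_x$ we argue in the same way, noting that $V(\cT_1F-\cL F)=O(|F|\bd^3)$.
\end{proof}

We begin with the terms for which any small gain is enough.

\begin{lemma}\label{four}
There is $\alpha_0\in(0,1/8)$, independent of $\kappa$, $K$ and $m$, such that the following holds when $\kappa\le\alpha_0/100$. For every noise free $H$ of weight $4$ there is a deterministic constant $\bar H$, depending only on $H$ and $\delta$, with
\[
|\bar H|\le C|H|\delta^4,\qquad [V(H-\bar H)]\le C|H|\delta^{\alpha_0/5}.
\]
For every odd quadratic $J$ we have $[\partial_x(VJ)]\le C|J|\delta^{\alpha_0/5}$.
\end{lemma}

\begin{proof}
With independent copies $g^{(j)}$ of $g$,
\[
\cL^nH(\theta;v)=\E\,H\Big(\theta;B_\theta^nv+\delta\sum_{j<n}\cD S_\theta^j\Gamma_\theta g^{(j)}\Big).
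\]
By Lemma \ref{lin}, the Gaussian sum and its $\theta$-derivatives have bounded variances. Hence $|\cL^nH|\le C(1+n)^{c_1}|H|$ for a fixed exponent $c_1$. We take $n_0=\lfloor\delta^{-\alpha_0}\rfloor$, with $\alpha_0$ so small that $n_0^{c_1+1}\le\delta^{-1/8}$. At weight four $\cT_1=\cL$, and Lemma \ref{rules} applied to each $\cL^nH$, $n<n_0$, gives
\[
[V(H-\cL^{n_0}H)]\le C|H|\delta^{1/8}.
\]
By Lemma \ref{decay}, $\|B_\theta^{n_0}v\|\le C\bd n_0^{-1/4}$. So $\cL^{n_0}H(\theta;v)$ differs from $H_0(\theta)=\cL^{n_0}H(\theta;0)$ by at most $C|H|\bd^4n_0^{-1/4}$. This difference costs $C|H|\delta^{\alpha_0/4-5\kappa}$. Finally $\cT_hH_0=H_0(\cdot+h)$. Applying Lemma \ref{rules} once more and integrating in $h$, we replace $H_0$ by $\bar H=\int_0^1H_0\,\md\theta$.

The first two steps apply to $\partial_x(VJ)$, using the last assertion of Lemma \ref{rules}. They leave $\cL^{n_0}J(\theta;0)$. This vanishes because $J$ is odd and the law of the Gaussian sum is invariant under reflection.
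\end{proof}

There are two kinds of terms of weight three, linear and cubic. For a linear polynomial $\Lambda$ we denote by $|\Lambda|'$ the norm $|\Lambda|$ in which $(1+|y|)^p$ is replaced by $1+|y|$.

\begin{lemma}\label{linear}
Let $\Lambda$ be even and linear. There is a noise free $H$ of weight $4$ with
\[
[V(\delta^2\Lambda-H)]\le C|\Lambda|'\delta^{1/4},\qquad |H|\le C|\Lambda|.
\]
Moreover $[V\delta^2\Lambda]\le C|\Lambda|'\delta^{-5\kappa}$.
\end{lemma}

\begin{proof}
The kernel of $\Lambda$ acting on $k$ is odd, hence of mass zero, and $a_1$ is a derivative by \eqref{ident}. Subtracting the mass $b(\theta)$ of the kernel acting on $\rho$, we get
\[
\Lambda=b(\theta)\cdot\rho+\Lambda'_x .
\]
The derivatives of $b$, and the total variations of the kernels of $\Lambda'$ and $\partial_\theta\Lambda'$, are at most $C|\Lambda|'$.

Put $F=\delta^2b(\theta)\cdot(1-M_\theta)^{-1}\rho$. By \eqref{symbol} and \eqref{mehler},
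\[
F-\cT_1F=\delta^2b\cdot\rho+\delta^2\Lambda''_x-H',
\]
where $\Lambda''$ is linear, $H'$ has weight four, and both have norms at most $C|\Lambda|'$. Let $H=H'-\delta^2k(\Lambda'-\Lambda'')^\sharp$. Then \eqref{product} gives
\[
V(\delta^2\Lambda-H)=V(F-\cT_1F)+\partial_x\big(V\delta^2(\Lambda'-\Lambda'')\big),
\]
and Lemma \ref{rules} applies. The last assertion follows because $\|VH\|\le C|\Lambda|'\bd^4$.
\end{proof}

\begin{lemma}\label{cubic}
There is a fixed exponent $c_2\ge1$ with the following property. Let $R_3$ be even and cubic, with bounded norms, and let $1\le n_1\le\delta^{-1}$ be an integer. There is a noise free $H$ of weight $4$ such that
\[
|H|\le Cn_1^{c_2},\qquad [V(R_3-H)]\le C\big(n_1^{c_2}\delta^{1/4}+n_1^{-1/4}\delta^{-5\kappa}\big).
\]
\end{lemma}

\begin{proof}
Let $F_n(\theta;v)=R_3(\theta;B_\theta^nv)$ for $0\le n\le n_2=\lfloor\delta^{-1}\rfloor$. By \eqref{mehler},
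\begin{equation}\label{LFn}
\cL F_n=F_{n+1}+\delta^2\Lambda_n,\qquad
\Lambda_n=3\,\E\,R_3\big(\theta;B_\theta^{n+1}v,\cD S_\theta^n\Gamma_\theta g,\cD S_\theta^n\Gamma_\theta g\big).
\end{equation}
By Lemma \ref{lin}, $\Lambda_n$ is $B_\theta^{n+1}$ followed by an even linear polynomial with norms $O((1+n)^{-3/2})$. The latter acts on $k$ through $\partial_xk$, because its kernel on $k$ has mass zero. It therefore meets only kernels of order one, whose first moments are bounded. Thus
\begin{equation}\label{Lambdan}
|\Lambda_n|'\le C(1+n)^{-3/2}.
\end{equation}
We write $R_3=\sum_{n<n_2}(F_n-F_{n+1})+F_{n_2}$ and distinguish three ranges.

1. For $n<n_1$, the norms of $F_n$ and $\Lambda_n$ are bounded by a fixed power of $n_1$. The polynomial $\cT_1F_n-\cL F_n$ has weight four. By \eqref{LFn} and Lemmas \ref{rules} and \ref{linear}, we can replace $\sum_{n<n_1}(F_n-F_{n+1})$ by a polynomial $H$ of weight four with $|H|\le Cn_1^{c_2}$, at a cost $Cn_1^{c_2}\delta^{1/4}$.

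2. For $n_1\le n<n_2$ we need a more precise form of \eqref{Th}. Fix $t\le\tau$ and $x$, and put $\theta=\Theta_t(x)$ and $\chi^{\rm lin}=S_\theta\chi_t+\delta\Gamma_\theta g_t$. By Proposition \ref{period}, $\chi_{t+1}=e+\chi^{\rm lin}+\chi^{\rm err}$ with
\[
|\chi^{\rm err}(x+y)|\le C\bd\,\big(\bd+|\Theta_t(x+y)-\theta|\big).
\]
Hence $\|\chi^{\rm err}\|_x\le C\bd^2$, while $\|\chi^{\rm lin}\|_x\le C(\bd+\delta\|g_t\|)$. Also $\Theta_{t+1}(x)=\theta+1+O(\bd)$ and $V_{t+1}=V_t+O(\bd)$. It follows from \eqref{cubicdecay} that, at the point $x$,
\[
(VF_n)_{t+1}=V_t\,F_n(\theta;\cD\chi^{\rm lin})+O(\bd^4n^{-5/4}).
\]
The first term on the right has conditional expectation $V_t\cL F_n$. Its centered part is bounded by $Cn^{-5/4}(\bd+\delta\|g_t\|)^3$. Furthermore $VF_n=O(\bd^3n^{-5/4})$ up to time $\tau+1$. The first two parts of Lemma \ref{rules} now give
\[
[V(F_n-F_{n+1}-\delta^2\Lambda_n)]\le Cn^{-5/4}\delta^{-5\kappa}.
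\]
By \eqref{Lambdan} and Lemma \ref{linear}, $[V\delta^2\Lambda_n]$ obeys the same bound. The sum over $n\ge n_1$ is $O(n_1^{-1/4}\delta^{-5\kappa})$.

3. By \eqref{cubicdecay}, $VF_{n_2}=O(\bd^3\delta^{5/4})$. Hence $[VF_{n_2}]\le C\delta^{1/4-4\kappa}\le Cn_1^{-1/4}\delta^{-5\kappa}$.
\end{proof}

We now fix
\[
\alpha_1=\frac{\alpha_0}{10c_2},\qquad \kappa=\frac{\alpha_1}{100},\qquad \alpha=\frac{\alpha_1}5,\qquad n_1=\lfloor\delta^{-\alpha_1}\rfloor .
\]

\begin{pro}\label{average}
There is a choice of $\varpi_4$, depending only on $\delta,f,D,\sigma$, such that $|\varpi_4|\le\delta^{7/2}$ and
\[
\big[Z_{\cdot+1}-PZ-\lambda\delta\,V\,e\cdot\Gamma_\Theta g\big]\le C\delta^{\alpha}.
\]
\end{pro}

\begin{proof}
We go through the terms of \eqref{mastereq}. The terms $VF_{\rm c}$, $\partial_x^2(VL)$ and the remainder cost $O(\delta^{1/4})$, by Lemmas \ref{mart} and \ref{rules}. The term $\partial_x(VJ)$ is covered by Lemma \ref{four}.

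By Lemma \ref{rules} we may replace $\delta^2c$ by $\int_0^1\cT_h(\delta^2c)\,\md h$. This polynomial is even, and it has only weights $3$ and $4$ because $c$ has mean zero. We add it to $R$. The result is $R_3+\delta^2\Lambda+H_1$, with $R_3$ even and cubic, $\Lambda$ even and linear, and $H_1$ of weight four. Lemmas \ref{linear} and \ref{cubic} replace it by a polynomial $H$ of weight four with $|H|\le C\delta^{-\alpha_0/10}$, at a cost $C\delta^\alpha$.

The construction of $H$ involves neither $\varpi_4$ nor $K$, $T$, $m$ or the initial datum. We can therefore put $\varpi_4=\bar H$. Lemma \ref{four} gives $|\varpi_4|\le C\delta^{4-\alpha_0/10}$ and $[V(H-\varpi_4)]\le C\delta^{\alpha_0/10}$.
\end{proof}

\section{The limit model}\label{sec:lim}

It remains to identify the noise. For integers $j\ge0$ we define the random distribution on the ring
\[
\zeta_j(\md y)=\frac1\varsigma\int_j^{j+1}\ell(\Theta_j(y)+s-j)\cdot\sigma W(\md s,\md y),
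\]
with $\Theta_j$ replaced by $0$ when $j\ge\tau$. The integral covers exactly one period. By \eqref{coef}, the conditional law of $\zeta_j$ given $\cF_j$ is thus that of a standard white noise in space, whatever $\Theta_j$ is. Adding independent Brownian bridges, we obtain a cylindrical Wiener process whose increments over the intervals $[j,j+1]$ are the $\zeta_j$. Let $\cZ$ be the solution of \eqref{she} driven by this process, written in the variables of \eqref{micro}.

We use the following facts about \eqref{she}, in the original variables. The solution is continuous and has bounded moments on $[0,T]\times\T$. For our initial data its increments are bounded in every $L^m(\Omega)$ by $C(|t-s|^{1/8}+|x-y|^{1/4})$, see \cite{Wal}. It is almost surely strictly positive, see \cite{Mue} and, on the circle, \cite{GP1}.

\begin{pro}\label{compare}
For every $m\ge2$,
\[
\sup_{n,x}\big\|\mathbf 1_{n\le\tau}(V_n-\cZ_n)(x)\big\|_{L^m(\Omega)}\le C\delta^\alpha .
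\]
\end{pro}

\begin{proof}
1. Let $\mathsf u(\theta,h,\cdot)$ be the kernel of $\ell(\theta)^TU_\theta(1,h)$. It satisfies Gaussian bounds, as does its $\theta$-derivative, and its mass is $\ell(\theta+h)^T$. By the stochastic Fubini theorem,
\[
\int_0^n\mathbf 1_{s<\tau}P^{1+n-s}\big(V_s\,e\cdot\Gamma_{\Theta_s}g_s\big)(x)\,\md s=\int_0^{n+1}\!\!\int\mathsf a(t,y)\,\sigma W(\md t,\md y),
\]
with the adapted integrand
\[
\mathsf a(t,y)=\int_{(t-1)\vee0}^{t\wedge n}\mathbf 1_{s<\tau}\int p_{1+n-s}(x-z)\,V_s(z)\,\mathsf u(\Theta_s(z),t-s,z-y)\,\md z\,\md s .
\]
We compare it with
\[
\tilde{\mathsf a}(t,y)=\mathbf 1_{j<n\wedge\tau}\,p_{n-j}(x-y)\,V_j(y)\,\ell(\Theta_j(y)+t-j)^T,\qquad j=\lfloor t\rfloor .
\]
Let $1\le t<n\wedge\tau$. On $\Omega_0$ we can replace $V_s(z)$ by $V_j(y)$ and $\Theta_s(z)$ by $\Theta_j(y)+s-j$, with errors $O(\bd(1+|z-y|))$. We then replace $p_{1+n-s}(x-z)$ by $p_{n-j}(x-y)$. By \eqref{heat},
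\[
\|(\mathsf a-\tilde{\mathsf a})(t)\|_{L^2}^2\le C\big(\bd^2(n-j)^{-1/2}+(n-j)^{-3/2}\big).
\]
The other times at which the integrands are not zero form a set of measure at most $2$, on which their $L^2$ norms are bounded. Thus $\delta^2\int\|\mathsf a-\tilde{\mathsf a}\|_{L^2}^2\,\md t$ is at most $C\bd^2$ on $\Omega_0$. It is at most $C$ everywhere. By \eqref{omega} and the Burkholder--Davis--Gundy inequality, the two stochastic integrals multiplied by $\delta$ differ by $O(\bd)$ in $L^m(\Omega)$.

Combining this with \eqref{duhamel}, Proposition \ref{average} and \eqref{prepared}, we find that on $\{n\le\tau\}$
\begin{equation}\label{discrete}
V_n=P^n\cZ_0+\lambda\varsigma\delta\sum_{j<n}P^{n-j}(\mathbf 1_{j<\tau}V_j\zeta_j)+\mathcal E_n,\qquad \big\|\mathbf 1_{n\le\tau}\mathcal E_n(x)\big\|_{L^m(\Omega)}\le C\delta^\alpha .
\end{equation}
We have removed the restriction to $\Omega_0$ by \eqref{omega}, since the other terms have bounded moments.

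2. The mild form of \eqref{she} is
\[
\cZ_n=P^n\cZ_0+\lambda\varsigma\delta\int_0^nP^{n-s}(\cZ_s\,\zeta(\md s)).
\]
For $j\le s<j+1$ we replace $\cZ_s$ by $\cZ_j$ and $P^{n-s}$ by $P^{n-j}$. The increments of $\cZ$ over a unit of time are $O(\delta^{1/2})$ in $L^m(\Omega)$, and $\int_0^n\|p_{n-s}-p_{n-\lfloor s\rfloor}\|_{L^2}^2\,\md s\le C$. Hence $\cZ$ satisfies \eqref{discrete} too, with an error $O(\delta^{1/2})$.

Let $d_n=\sup_x\|\mathbf 1_{n\le\tau}(V_n-\cZ_n)(x)\|_{L^m(\Omega)}$. We subtract the two equations. Burkholder's inequality, in the filtration enlarged by the bridges, gives
\[
d_n^2\le C\delta^{2\alpha}+C\delta^2\sum_{j<n}(n-j)^{-1/2}d_j^2 .
\]
Iterating once, we get $d_n^2\le C\delta^{2\alpha}+C\delta^4\sum_{j<n}d_j^2$. Since $n\le T\delta^{-4}$, Gronwall's lemma concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that \eqref{prepared} holds. Take $m$ large in Proposition \ref{compare} and use a union bound over the $O(\delta^{-6})$ integer points $(n,x)$. On $\Omega_0$ the oscillation of $V$ over unit boxes is $O(\bd)$. The largest oscillation of $\cZ$ over such boxes tends to zero in probability, since in the original variables $\cZ$ is continuous and its law does not depend on $\eps$. Therefore
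\[
\sup_{t\le\tau}\|V_t-\cZ_t\|\to0\quad\text{in probability}.
\]
On the event $\{\sup_{t\le t_*}\|\log\cZ_t\|\le K-1\}$, outside a set of vanishing probability, the first bound in \eqref{stop1} is then strict at time $\tau$. By Proposition \ref{trap} so are the other bounds defining $\tau$, and thus $\tau=t_*$. By positivity of $\cZ$ the probability of this event tends to $1$ as $K\to\infty$, and it does not depend on $\eps$.

When $\tau=t_*$ we have $\|\rho_t\|\le\bd$ and
\[
\phi_t-\Big(1+\frac{\varpi_2\delta^2+\varpi_4}\lambda\Big)t=\frac1\lambda\log V_t+O(\bd),\qquad 0\le t\le t_* .
\]
The left hand side does not depend on $K$. Returning to the original variables, we obtain the conclusions of the theorem with
\[
\omega_\eps=\frac1{\eps^2}\Big(1+\frac{\varpi_2\,\eps+\varpi_4}{\lambda}\Big).
\]

For a general datum we use Proposition \ref{layer}. It provides an integer $t_1=O(|\log\delta|)$ such that, with probability tending to $1$, the phase minus $t$ stays uniformly close to $\hin(\eps\,\cdot)$ on $[0,t_1]$, and $\chi_{t_1}-t_1e$ satisfies \eqref{prepared}. We apply the first part of the proof from time $t_1$. In the original variables this shifts time by $\eps^2t_1$ and the height by $O(\eps t_1)$. Both shifts tend to zero and the limit is continuous, so the theorem follows.
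\end{proof}

\section{Ginzburg--Landau models}\label{sec:gl}

The reaction in \eqref{cgleq} has a circle of equilibria, like the drift in \cite{BC}. A rotating frame turns this circle into a limit cycle.

\begin{proof}[Proof of Theorem \ref{cgl}]
The complex noise is invariant in law under deterministic rotations. Hence $u=e^{2\pi it/\eps^2}\psi^\eps$ solves \eqref{model} in $\mathbb C=\R^2$, with $\sigma=I$, $D=1+ib$ and
\[
f(u)=2\pi iu+(1+ic)(1-|u|^2)u .
\]
Along the flow of $f$, $(\log|u|)'=1-|u|^2$ and $(\arg u)'=2\pi+c(1-|u|^2)$. So $\gamma(\theta)=e^{2\pi i\theta}$, $\cB=\mathbb C\setminus\{0\}$ and
\[
2\pi\Phi(u)=\arg u-c\log|u|,\qquad 2\pi\,\ell(\theta)\cdot z=\mathrm{Im}\big((1-ic)z/\gamma(\theta)\big).
\]
Formulas \eqref{coef} give
\[
\nu=1+bc,\qquad \beta=2\pi(c-b),\qquad \varsigma^2=\frac{1+c^2}{4\pi^2}.
\]
Writing perturbations as $\gamma\,(y_1+iy_2)$, the linearized equation at wave number $q$ has the constant matrix
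\[
\begin{pmatrix}-2-q^2&bq^2\\-2c-bq^2&-q^2\end{pmatrix}.
\]
Its trace is $-2-2q^2$ and its determinant is $2(1+bc)q^2+(1+b^2)q^4$. The eigenvalues are $0$ and $-2$ at $q=0$, and they have negative real parts for $q\ne0$. Thus (H1) and (H2) hold. We apply Theorem \ref{main}, multiply the phase by $2\pi$, and put $C_\eps=2\pi(\omega_\eps-\eps^{-2})$.
\end{proof}

\appendix

\section{The initial layer}\label{app}

We show here that a general datum is first projected on the cycle by the flow of $f$. We use the variables of \eqref{micro}, with $u(0)=\uin(\eps\,\cdot)$.

\begin{pro}\label{layer}
Under the hypotheses of Theorem \ref{main}, there is an integer $t_1=O(|\log\delta|)$ such that, with probability tending to $1$, the solution stays in $\cB$ on $[0,t_1]$ and
\[
\sup_{t\le t_1}\|\phi_t-t-\hin(\eps\,\cd)\|+\|\rho_{t_1}\|\le\delta^{1-\kappa/2},
\]
where $\hin(\eps\,\cd)$ denotes the function $x\mapsto\hin(\eps x)$.
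\end{pro}

\begin{proof}
Put $b=\delta^{1-\kappa/8}$ and $\bar u_0=Pu(0)$. By H\"older continuity,
\[
\|u(0)-\bar u_0\|+\|\partial_x\bar u_0\|+\|\partial_x^2\bar u_0\|\le Cb .
\]
In particular $\bar u_0$ takes its values in a fixed compact subset of $\cB$. Let $\bar u(t,x)=\varphi_t(\bar u_0(x))$. By \eqref{flow}, its first two derivatives in $x$ are $O(b)$, uniformly in $t$. For a suitable integer $t_1=O(|\log\delta|)$, the field $\bar u(t_1)$ is within distance $\delta$ of the cycle. Since $\Phi(\bar u(t))=\Phi(\bar u_0)+t$, it is enough to show that $\|u-\bar u\|\le C\delta^{1-\kappa/4}$ on $[0,t_1]$.

Let $\mathcal U(t,s)$ be the propagator of $D\partial_x^2+f'(\bar u)$. We claim that, for every $\eta>0$ and small $\delta$,
\begin{equation}\label{growth}
\|\mathcal U(t,s)\|_{L^\infty\to L^\infty}\le C_\eta\,e^{\eta(t-s)} .
\end{equation}
By Lemma \ref{lin}, $\|U_\theta(n,0)\|_{L^\infty\to L^\infty}\le C_0$ for all $n$ and $\theta$. Choose $n$ with $2C_0\le e^{\eta n}$. Given $t$ and $x$, let $\theta=\Phi(\bar u_0(x))+t$. By \eqref{flow},
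\[
|f'(\bar u(t+s,x+y))-f'(\gamma(\theta+s))|\le C(e^{-ct}+b|y|),\qquad s\ge0 .
\]
Both propagators have Gaussian bounds on intervals of length $n$. Duhamel's formula therefore gives
\[
|(\mathcal U(t+n,t)z-U_\theta(n,0)z)(x)|\le C_n(e^{-ct}+b)\|z\| .
\]
So $\mathcal U(t+n,t)$ has norm at most $2C_0$ when $t$ is large and $\delta$ is small. This proves \eqref{growth}.

Let $g(t)=\int_0^te^{(t-s)D\partial_x^2}\sigma\,\md W_s$. Since $t_1$ is logarithmic, $\delta\|g\|\le b$ on $[0,t_1]$ with probability tending to $1$. On this event $z=u-\bar u-\delta g$ satisfies, as long as $\|z\|\le1$,
\[
\partial_tz=D\partial_x^2z+f'(\bar u)z+O(b+\|z\|^2),\qquad \|z(0)\|\le Cb .
\]
We choose $\eta$ so that $e^{\eta t_1}\le\delta^{-\kappa/8}$. Then \eqref{growth} gives
\[
\sup_{s\le t}\|z(s)\|\le C\delta^{-\kappa/8}\Big(b+\sup_{s\le t}\|z(s)\|^2\Big),\qquad t\le t_1 .
\]
By continuity $\|z\|\le C\delta^{1-\kappa/4}$ on $[0,t_1]$, as required.
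\end{proof}

\end{document}
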